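\documentclass[oneside,leqno,a4paper]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
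\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[H\"older regularity for degenerate SPDEs]
{H\"older regularity for stochastic $p$-Laplace systems\\ and porous medium equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the stochastic $p$-Laplace system have locally
H\"older continuous gradients, and that solutions of the stochastic porous
medium and fast diffusion equations are locally H\"older continuous. The
results hold in every dimension, for $p>\max\{1,2d/(d+2)\}$ and
$m>(d-2)_+/(d+2)$, and with nonlinear multiplicative noise. For $p\geq2$ and
$m\geq1$, the noise may also contain a transport term of any size whose
coefficients are only H\"older continuous. The argument is a pathwise blow-up.
On intrinsic cylinders that follow a Brownian path, the rescaled noise vanishes
at a polynomial rate, and the solution is close to a solution of the
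deterministic equation. These cylinders are not adapted, so the comparison is
prepared in advance on a countable grid. The H\"older exponent is deterministic,
and the H\"older norm has moments of all orders whenever the energy does.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cO\subset\R^d$ be bounded and open, and put $S(a):=\abs a^{p-2}a$. We
study the stochastic $p$-Laplace system
\begin{equation}\label{eq:P}\tag{P}
 du=\diver\bigl(S(\nabla u)+\tfrac12\nabla u\,\Sigma\bigr)\,dt
 +\sum_{k\geq1}\bigl(\nabla u\,\sigma_k+g_k(t,x,u)\bigr)\,dW_k
\end{equation}
for $u:(0,T)\times\cO\to\R^N$, and the stochastic porous medium equation with
exponent $m=p-1$,
\begin{equation}\label{eq:M}\tag{M}
 du=\bigl(\Delta S(u)+\tfrac12\nabla^2:(u\Sigma)\bigr)\,dt
 +\sum_{k\geq1}\bigl(\diver(u\sigma_k)+g_k(t,x,u)\bigr)\,dW_k,
\end{equation}
for real-valued $u$ of either sign. Here $\Sigma:=\sum_k\sigma_k\otimes\sigma_k$.
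If the fields $\sigma_k$ are divergence free and $\Sigma$ is constant, as in the
Kraichnan model, the terms containing $\Sigma$ are the It\^o corrections of
Stratonovich transport noise. We show that both equations keep the interior
H\"older regularity of their deterministic counterparts.

To state this, write $Du:=\nabla u$ for \eqref{eq:P} and $Du:=u$ for
\eqref{eq:M}. We find a deterministic $\beta>0$ such that, almost surely,
\begin{equation}\label{eq:intro-path}
 Du\in C^\beta_{\mathrm{loc}}\bigl((0,T)\times\cO\bigr).
\end{equation}
If the energy of $u$ has moments of all orders, then also
\begin{equation}\label{eq:intro-mean}
 \E\norm{Du}_{C^\beta(\cK)}^q<\infty
 \qquad\text{for all }q<\infty\text{ and }\cK\Subset(0,T)\times\cO.
\end{equation}
No initial or boundary condition enters, and uniqueness of $u$ is not needed.

Without noise, continuity for the porous medium equation goes back to
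Caffarelli--Friedman \cite{CF}. H\"older continuity, and H\"older continuity
of the gradient for the $p$-Laplace system, were proved by
DiBenedetto--Friedman \cite{DF84,DF85}; see also \cite{DiB,DGV}, and
\cite{Liao} for solutions that change sign.

With noise, \eqref{eq:P} and \eqref{eq:M} are the two model problems of the
variational theory \cite{KR,LR,BDR}. Entropy solutions of the porous medium
equation with nonlinear noise were constructed in \cite{DGG}. Much less is known
about regularity. For the $p$-Laplace system, Gess \cite{G12} obtained strong
solutions and Wichmann \cite{Wi} studied regularity in time. Breit \cite{Br}
proved second-order Sobolev estimates and, under further hypotheses,
$\nabla u\in L^q$ for every finite $q$. For the porous medium equation, Gess
\cite{G14} proved continuity when the noise is linear in $u$, by a change of
unknown that removes the stochastic integral. For nonlinear noise,
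Dareiotis--Gess \cite{DG} proved boundedness and Bruno--Gess--Weber \cite{BGW}
proved optimal Sobolev regularity.

H\"older estimates are available for uniformly parabolic equations
\cite{DDH,HWW,DL}. Agresti--Sauerbrey--Veraar \cite{ASV} treat measurable
diffusion matrices together with transport noise of class $C^{3+\delta}$, by
means of stochastic flows. Their overview of the field lists only supremum
bounds in the degenerate case. As far as we know, \eqref{eq:intro-path} was
open for both equations when $p\neq2$ and the noise is nonlinear in $u$, even
for $\sigma=0$. The linear method of \cite{DDH,HWW} subtracts a stochastic
convolution and relies on its smoothing effect, which is not available for a
degenerate operator. The fields $\sigma_k$ allowed here need not generate a flow
of diffeomorphisms.

Our starting point is the recent paper of Erceg--Karlsen--Konatar--Mitrovi\'c
\cite{EKKM} on initial traces for stochastic conservation laws. They construct a
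countable family of stochastic integrals, fix one realization, and observe that
the stochastic terms disappear under blow-up. A deterministic theorem can then
be applied to that realization. We use the same plan, with the
DiBenedetto--Friedman theorem in the place of Panov's compactness theorem.

Three features of the present problem require changes. First, a trace theorem
needs the blow-up at almost every center and along a subsequence, whereas
continuity needs it at every center and at every small scale. We therefore prove
that the rescaled noise vanishes at a polynomial rate, which survives a union
bound over polynomially many cylinders. Second, the natural cylinders have
radius $r$ and duration $r^2\lambda^{2-p}$, where $\lambda$ is the size of $Du$
on the cylinder itself. They depend on the future and cannot be used in an It\^o
integral. Instead, we attach a solution of the deterministic equation to each
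point of a fixed grid, and control its distance to $u$ up to stopping times. The
relevant grid point is selected after the realization has been fixed. Third,
transport noise does not vanish under rescaling. We let the cylinders move with
the noise frozen at one point, and only the remainder has to be small.

The remaining ingredients also have precedents. Intrinsic scaling is due to
DiBenedetto \cite{DiB}, and comparison with $p$-caloric maps underlies the
deterministic Schauder theory \cite{Mi,KM}. Removing constant transport noise by
a random translation is classical \cite{Kr}. A random scale below which the
deterministic iteration runs resembles the minimal scale in stochastic
homogenization \cite{AS}.

Section~\ref{sec:framework} contains the hypotheses and the main theorem.
Section~\ref{sec:det} collects the deterministic estimates.
Section~\ref{sec:blowup} carries out the countable preparation and the blow-up,
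and Section~\ref{sec:iteration} iterates it for a fixed realization.
Section~\ref{sec:final} deduces H\"older continuity and the moment bounds.

\section{Stochastic and variational framework}\label{sec:framework}

\subsection{The noise and its coefficients}

We work on a filtered probability space
$(\Omega,\mathcal F,(\mathcal F_t),\mathbb P)$ that satisfies the usual
conditions and carries independent $(\mathcal F_t)$-Brownian motions
$(W_k)_{k\geq1}$. Bars denote Euclidean norms of vectors and matrices, and
$\ell^2$ norms of sequences such as $\sigma=(\sigma_k)$ and $g=(g_k)$. For
\eqref{eq:M} we set $N=1$.

\begin{assumption}\label{ass}
The exponent satisfies $p>\max\{1,2d/(d+2)\}$. There are $K\geq1$ and
$\gamma\in(0,1)$ such that the following conditions hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The fields $\sigma_k:\R^d\to\R^d$ are deterministic, and
$$
 \abs{\sigma(x)}\leq K,\qquad
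 \abs{\sigma(x)-\sigma(x')}\leq K\abs{x-x'}^\gamma.
$$
If $p<2$, then $\sigma=0$.
\item The map $g=g(\omega,t,x,v)$ is progressively measurable in $(\omega,t)$
and Borel in $(x,v)$, jointly. For \eqref{eq:P}, it satisfies
$\abs{g(t,x,v)}\leq K(1+\abs v)$ and
$$
 \abs{g(t,x,v)-g(t,x',v')}
 \leq K\bigl(\abs{x-x'}^\gamma(1+\abs v)+\abs{v-v'}^\gamma+\abs{v-v'}\bigr).
$$
For \eqref{eq:M}, we only require
$\abs{g(t,x,v)}\leq K(1+\abs v)^{\min\{1,p/2\}}$.
\end{enumerate}
\end{assumption}

For \eqref{eq:M}, the condition on $p$ reads $m>(d-2)_+/(d+2)$. The assumption
remains true, with a larger $K$, when $\gamma$ is decreased.

\subsection{Solutions and the main result}

\begin{definition}[Local solution]\label{def:sol}
A solution of \eqref{eq:P} is an adapted process with paths in
$$
 C([0,T];L^2(\cO))\cap L^p(0,T;W^{1,p}(\cO)).
$$
A solution of \eqref{eq:M} is an adapted process with paths in
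$$
 C([0,T];H^{-1}(\cO))\cap L^p((0,T)\times\cO).
$$
In both cases, the time-integrated equation, tested against any function in
$C_c^\infty(\cO;\R^N)$, is required to hold almost surely for all $t\in[0,T]$.
\end{definition}

This class contains the variational solutions of \cite{KR,LR,BDR} and the
entropy solutions of \cite{DGG}. It also contains martingale solutions with
the stated regularity. No entropy inequality is imposed, and no weak derivative
of $u$ is assumed in \eqref{eq:M}. We measure the size of a solution by
$$
 \cN:=\norm{\nabla u}_{L^p((0,T)\times\cO)}
      +\sup_{t\leq T}\norm{u(t)}_{L^2(\cO)}
 \quad\text{for \eqref{eq:P}},\qquad
 \cN:=\norm{u}_{L^p((0,T)\times\cO)}
 \quad\text{for \eqref{eq:M}}.
$$
H\"older norms include the supremum norm and refer to the Euclidean distance in
space--time.

\begin{theorem}[Interior H\"older regularity]\label{thm:main}
Let Assumption~\ref{ass} hold. There are $\beta\in(0,1)$ and $\kappa\geq1$,
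depending only on $d,N,p,\gamma$, with the following property. For every
solution $u$ of \eqref{eq:P} or \eqref{eq:M}, there are an event $\Omega_*$ of
probability one and a random variable $Y\geq1$, with $\E Y^q\leq C_q$ for all
$q<\infty$, such that on $\Omega_*$ the function $Du$ has a continuous
representative and
\begin{equation}\label{eq:main}
 \norm{Du}_{C^\beta(\cK)}\leq C_\cK\,(Y+\cN)^\kappa
 \qquad\text{for every compact }\cK\subset(0,T)\times\cO.
\end{equation}
In particular,
\begin{equation}\label{eq:main-mean}
 \E\norm{Du}_{C^\beta(\cK)}^q\leq C_{\cK,q}\bigl(1+\E\cN^{\kappa q}\bigr)
 \qquad\text{for every }q\in[1,\infty).
\end{equation}
Apart from the indicated subscripts, the constants depend only on
$d,N,p,\gamma,K,T$, and $\cO$.
\end{theorem}

\section{The deterministic regularity principle}\label{sec:det}

Let $\cL:=\diver$ for \eqref{eq:P} and $\cL:=\Delta$ for \eqref{eq:M}. Without
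noise, both equations become
\begin{equation}\label{eq:det}
 \partial_tw=\cL S(Dw).
\end{equation}
We write $B_\rho$ for the ball of radius $\rho$ centered at the origin,
$Q_\rho:=(-\rho,\rho)\times B_\rho$, and $B:=B_{1/2}$.

The two problems are treated together through a Gelfand triple
$V\subset H\subset V^*$ on $B$:
$$
 V=W_0^{1,p}(B;\R^N),\ H=L^2(B;\R^N)\quad\text{for \eqref{eq:P}},\qquad
 V=L^p(B),\ H=H^{-1}(B)\quad\text{for \eqref{eq:M}}.
$$
The embedding $V\subset H$ follows from the lower bound on $p$. We give $V$ the
norm $\norm{Dv}_{L^p(B)}$. For \eqref{eq:M}, the inner product is
$(v,v')_H=\langle v,\mathcal Gv'\rangle$, where $\mathcal G$ is the inverse of
$-\Delta$ with Dirichlet conditions. An element $f\in V^*$ then acts on a test
function $\zeta$ through $\langle f,-\Delta\zeta\rangle$. For $F\in L^{p'}(B)$,
define $D^*F\in V^*$ by $\langle D^*F,v\rangle:=\int_BF\cdot Dv$. In both cases,
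$-D^*F$ acts on test functions as the distribution $\cL F$.

We shall use the elementary inequality
\begin{equation}\label{eq:mono}
 (S(a)-S(a'))\cdot(a-a')\geq c\,(\abs a+\abs{a-a'})^{p-2}\abs{a-a'}^2.
\end{equation}
For $F,F'\in L^p$, put $\Theta:=\int(S(F)-S(F'))\cdot(F-F')$. Then
\eqref{eq:mono}, together with H\"older's inequality when $p<2$, gives
\begin{equation}\label{eq:mono-int}
 \norm{F-F'}_{L^p}\leq C(M)\,\Theta^{1/\max\{p,2\}}
 \qquad\text{if }\norm F_{L^p}\leq M\text{ and }\Theta\leq1.
\end{equation}

By a \emph{weak solution} of \eqref{eq:det} we mean a distributional solution in
the following class. For \eqref{eq:P}, $w\in C_tL^2_x\cap L^p_tW^{1,p}_x$. For
\eqref{eq:M}, $w$ is bounded, $w\in C_tL^p_x$, and $S(w)\in L^2_tH^1_x$. The
next theorem is the only nonlinear regularity result that we quote. For
\eqref{eq:P}, see \cite{DF84,DF85} and \cite[Chapters~VIII and~IX]{DiB}. For
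\eqref{eq:M}, it combines the local supremum bounds in \cite[Appendix~B]{DGV},
applied to the positive and negative parts of $w$, with the H\"older estimate in
\cite{Liao}.

\begin{theorem}[Deterministic interior estimate]\label{thm:DF}
Let $p>\max\{1,2d/(d+2)\}$. There is $\beta_0=\beta_0(d,N,p)\in(0,1/4]$ such
that every weak solution of \eqref{eq:det} in $Q_{1/3}$ with
$\norm{Dw}_{L^p(Q_{1/3})}\leq M$ satisfies
$$
 \norm{Dw}_{C^{\beta_0}(Q_{1/4})}\leq C(d,N,p,M).
$$
\end{theorem}

For \eqref{eq:M}, our comparison functions will only be known to lie in $L^p$.
This turns out to be enough.

\begin{lemma}[Distributional solutions of the porous medium equation]
\label{lem:veryweak}
Let $w\in L^p(Q_{1/2})$ solve $\partial_tw=\Delta S(w)$ in the sense of
distributions, with $\norm w_{L^p(Q_{1/2})}\leq M$. Then
$\norm w_{C^{\beta_0}(Q_{1/4})}\leq C(d,p,M)$ and
$\nabla S(w)\in L^2_{\mathrm{loc}}(Q_{1/4})$.
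\end{lemma}

\begin{proof}
Let $J:=(-\frac12,\frac12)$, and choose $\chi\in C_c^\infty(B;[0,1])$ equal to
one on $B_{2/5}$. Put $v:=\chi w$ and $F:=S(w)\in L^{p'}$. Since
$S(v)=\chi^{p-1}F$,
$$
 \partial_tv=\Delta S(v)+R,\qquad
 R:=\Delta\bigl((\chi-\chi^{p-1})F\bigr)-2\diver(F\nabla\chi)+F\Delta\chi.
$$
The source $R$ belongs to $L^{p'}(J;W^{-2,p'})$, and its spatial support is a
compact subset of $B\setminus B_{2/5}$. Since $\mathcal G$ maps $L^p(B)$ into
$W^{2,p}(B)$, we have $R\in L^{p'}(J;V^*)$. All terms have compact spatial
support, so the equation holds in $L^{p'}(J;V^*)$, and $v\in C(\overline J;H)$.

By mollification, choose smooth compactly supported sources $R_n$ that vanish on
$J\times B_{1/3}$ and converge to $R$ in $L^{p'}(J;V^*)$. Choose also initial
values in $C_c^\infty(B)$ that converge to $v(-\frac12)$ in $H$. Let $v_n$ solve
the corresponding problems with zero Dirichlet data. These are bounded weak
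solutions \cite[Chapter~5]{Va}. The energy identity in $H$ for $v_n-v$ gives
$$
 \int_{Q_{1/2}}(S(v_n)-S(v))(v_n-v)
 \leq o(1)\bigl(1+\norm{v_n-v}_{L^p(Q_{1/2})}\bigr).
$$
The left side is at least $c\norm{v_n-v}_{L^p}^p-C\norm v_{L^p}^p$. Thus $(v_n)$
is bounded in $L^p$, and \eqref{eq:mono-int} shows that $v_n\to v$ in $L^p$.

In $Q_{1/3}$, the functions $v_n$ solve \eqref{eq:det} and $v=w$.
Theorem~\ref{thm:DF} bounds $v_n$ in $C^{\beta_0}(Q_{1/4})$. The Caccioppoli
inequality then bounds $\nabla S(v_n)$ in $L^2_{\mathrm{loc}}(Q_{1/4})$. Both
bounds pass to the limit.
\end{proof}

The iteration needs an estimate that is linear in the distance of $Dw$ from a
constant. The following form covers the degenerate and nondegenerate regimes at
once.

\begin{proposition}[Linear estimate around a constant]\label{prop:linear}
For every $C_0$, there is $C_1=C_1(d,N,p,C_0)\geq1$ with the following property.
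Let $w$ solve \eqref{eq:det} in $Q_{1/2}$, as a weak solution for \eqref{eq:P}
and as in Lemma~\ref{lem:veryweak} for \eqref{eq:M}. Let the constant $A$ and
the number $\mu>0$ satisfy $\abs A+\mu=1$. If
$\norm{Dw-A}_{L^p(Q_{1/2})}\leq C_0\mu$, then
$$
 \norm{Dw-A}_{C^{\beta_0}(Q_{1/8})}\leq C_1\mu.
$$
\end{proposition}

\begin{proof}
Theorem~\ref{thm:DF} and Lemma~\ref{lem:veryweak} give
$\norm{Dw-A}_{C^{\beta_0}(Q_{1/4})}\leq C$. By interpolation with the $L^p$
bound, there is $\mu_*\in(0,\frac12)$, depending only on $d,N,p,C_0$, such that
$\abs{Dw-A}\leq\frac14$ in $Q_{1/4}$ whenever $\mu\leq\mu_*$. If $\mu>\mu_*$,
the claim holds with $C_1=C/\mu_*$.

Suppose that $\mu\leq\mu_*$. Then $\abs A\geq\frac12$. On the ball of radius
$\frac14$ around $A$, the derivative $S'$ is smooth, bounded, and uniformly
positive definite. For \eqref{eq:M}, the function $Z=w-A$ is a weak solution of
\begin{equation}\label{eq:linearized}
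 \partial_tZ=\diver\bigl(S'(Dw)\nabla Z\bigr)\qquad\text{locally in }Q_{1/4}.
\end{equation}
For \eqref{eq:P}, the difference quotients of $w$ solve uniformly parabolic
linear systems. The Caccioppoli inequality gives
$\nabla^2w\in L^2_{\mathrm{loc}}$, and each column $Z$ of $\nabla w-A$ solves
\eqref{eq:linearized}.

The coefficients in \eqref{eq:linearized} are uniformly parabolic and bounded in
$C^{\beta_0}$. The interior estimate for such linear systems \cite{Sch} bounds
the $C^{1/4}$ norm of $Z$ on a smaller cylinder by its $L^2$ norm on a larger
one. By the usual interpolation and covering argument, the $L^2$ norm may be
replaced by the $L^1$ norm. Hence
$\norm Z_{C^{1/4}(Q_{1/8})}\leq C\norm Z_{L^1(Q_{1/4})}\leq C\mu$.
\end{proof}

\section{Blow-up along Brownian paths}\label{sec:blowup}

We first fix the exponents. Since $p>2d/(d+2)$, we can choose
\begin{equation}\label{eq:ell}
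 \ell>\frac{d+2}2\qquad\text{with}\qquad \ell(2-p)<2.
\end{equation}
After decreasing $\gamma$, we assume that
$\gamma\leq\min\{\frac12,\,2-\ell(2-p)\}$. Set
$$
 \alpha:=\frac{\gamma}{100p},\qquad b:=3+\ell p>4.
$$
If $0<r<1$ and $r^\alpha\leq\lambda\leq r^{-\ell}$, then the intrinsic time
$\tau:=r^2\lambda^{2-p}$ satisfies
\begin{equation}\label{eq:tau}
 r^b\leq\tau\leq r^\gamma,\qquad\text{and}\qquad
 \tau\leq r^{3/2}\quad\text{if }p\geq2.
\end{equation}
Unless stated otherwise, $C$ and $c$ denote positive deterministic constants
that depend only on $d,N,p,\gamma,K$.

\subsection{Countable preparation of the comparison maps}

The Gaussian field $X(t,x):=\sum_k\sigma_k(x)W_k(t)$ satisfies
$$
 \E\abs{X(t,x)-X(t',x')}^q\leq
 C_{q,T}\bigl(\abs{t-t'}^{1/2}+\abs{x-x'}^\gamma\bigr)^q.
$$
By Kolmogorov's criterion, it has a version such that
\begin{equation}\label{eq:X}
 \abs{X(t,x)-X(t',x')}\leq
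 Y_0\bigl(\abs{t-t'}^{1/3}+\abs{x-x'}^{\gamma/2}\bigr)
 \qquad\text{on }[0,T]\times\overline\cO,
\end{equation}
where $Y_0$ has moments of all orders. For $z=(t_0,x_0)\in(0,T)\times\cO$, let
$$
 \xi_z(t):=x_0-X(t,x_0)+X(t_0,x_0).
$$
This path passes through $z$. It is not adapted before time $t_0$, and it will
never appear in a stochastic integral.

A \emph{grid datum} is a tuple $\mathfrak p=(r,s,\bar x,\bar y)$ with
$r\in\{2^{-1},2^{-2},\dots\}$ and
$$
 s\in\varepsilon\mathbb Z\cap[0,T),\qquad
 \bar x,\bar y\in\varepsilon\mathbb Z^d\cap\cO,\qquad
 \text{where }\varepsilon:=r^{b+4/\gamma}.
$$
To each grid datum we attach an adapted path and a stopping time,
$$
 \xi(t):=\bar y-X(t,\bar x)+X(s,\bar x),\qquad
 \varsigma:=T\wedge\inf\{t\geq s:\dist(\xi(t),\R^d\setminus\cO)\leq r/2\}.
$$
For $s\leq t\leq\varsigma$ and $y\in B$, define
$$
 U(t,y):=r^{-1}u(t,\xi(t)+ry)\quad\text{for \eqref{eq:P}},\qquad
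 U(t,y):=u(t,\xi(t)+ry)\quad\text{for \eqref{eq:M}}.
$$
Data with $\varsigma=s$ are discarded. In both cases,
$DU(t,y)=Du(t,\xi(t)+ry)$. With $\sigma$, $g$, and $u$ evaluated at the point
$\xi(t)+ry$, put
$$
 \bar\sigma_k:=\sigma_k(\bar x),\qquad
 \delta_k:=\sigma_k-\bar\sigma_k,\qquad
 G_k:=
 \begin{cases}
  g_k-\fint_Bg_k\,dy&\text{for \eqref{eq:P}},\\
  rg_k&\text{for \eqref{eq:M}}.
 \end{cases}
$$
The size of the noise in the moving frame is measured by
\begin{equation}\label{eq:h}
 h(t):=\norm{\delta(t)}_{L^\infty(B)}\norm{DU(t)}_{L^2(B)}
       +\norm{G(t)}_{L^2(B)}.
\end{equation}
The first term is absent if $p<2$. Almost surely, $h\in L^2(s,\varsigma)$.

\begin{lemma}[The equation in a moving frame]\label{lem:frame}
On $[s,\varsigma]$, in the sense of distributions on $B$,
\begin{equation}\label{eq:frame}
 dU=r^{-2}\bigl(\cL S(DU)+f\bigr)\,dt+r^{-1}\sum_kn_k\,dW_k+d\pi.
\end{equation}
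Here $\pi$ is a continuous process independent of $y$, and $\pi=0$ for
\eqref{eq:M}. The processes $f$ and $n$ are progressively measurable, $f=0$ if
$p<2$, and
\begin{equation}\label{eq:fn}
 \norm f_{V^*}+\norm n_{\ell^2(H)}\leq Ch.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Xi_k$ be the coefficient of $dW_k$ in the equation for $u$. Since
$d\xi=-\sum_k\bar\sigma_k\,dW_k$, the It\^o--Wentzell formula for distributions
\cite{Kr} shows that translation by $\xi$ has two effects. It replaces $\Xi_k$
by $\Xi_k-(\bar\sigma_k\cdot\nabla)u$, and it adds the drift
$$
 \sum_k\Bigl(\tfrac12(\bar\sigma_k\cdot\nabla)^2u
 -(\bar\sigma_k\cdot\nabla)\Xi_k\Bigr).
$$
We combine this drift with the term containing $\Sigma$, insert
$\sigma_k=\bar\sigma_k+\delta_k$, and rescale in space.

For \eqref{eq:P}, this gives \eqref{eq:frame} with
$d\pi=r^{-1}\sum_k(\fint_Bg_k)\,dW_k$, $n_k=\nabla U\,\delta_k+G_k$, and
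$$
 f=\diver\sum_k\Bigl(\tfrac12(\nabla U\sigma_k)\otimes\delta_k
   -\tfrac12(\nabla U\delta_k)\otimes\bar\sigma_k
   -G_k\otimes\bar\sigma_k\Bigr).
$$
For \eqref{eq:M}, it gives $n_k=\diver(U\delta_k)+G_k$ and the drift
$\sum_k\bigl(\frac12\nabla^2:(U\delta_k\otimes\delta_k)
-\diver(G_k\bar\sigma_k)\bigr)$. The latter is represented in $V^*$ by
$$
 \langle f,v\rangle:=\sum_k\int_B\Bigl(\tfrac12U\,\delta_k\otimes\delta_k
 :\nabla^2\mathcal Gv+G_k\,\bar\sigma_k\cdot\nabla\mathcal Gv\Bigr)\,dy.
$$
If $p<2$, then $\sigma=0$ and $f=0$. If $p\geq2$, then $L^p(B)\subset L^2(B)$,
and $\mathcal G$ maps $L^2(B)$ into $H^2(B)$. Thus \eqref{eq:fn} follows from
the Cauchy--Schwarz inequality and $\abs\sigma\leq K$.
\end{proof}

We now split $U$ into a solution of the deterministic equation and an error. The
error is controlled by the increasing process
$$
 \Gamma(t):=r^{-2}\int_s^t
 \bigl(h^2+\mathbf 1_{\{p\geq2\}}h^{p'}\bigr)\,dt'.
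$$

\begin{lemma}[Comparison map]\label{lem:comparison}
For every grid datum, there is an adapted process $e$ with paths in
$C([s,\varsigma];H)\cap L^p(s,\varsigma;V)$ such that, almost surely,
$w:=U-e-\pi$ solves
\begin{equation}\label{eq:w}
 \partial_tw=r^{-2}\cL S(Dw)\qquad\text{in }(s,\varsigma)\times B.
\end{equation}
For $\Lambda>0$, let
$\varsigma_\Lambda:=\varsigma\wedge\inf\{t:\Gamma(t)>\Lambda\}$ and
$$
 \cD(t):=r^{-2}\int_s^t\!\int_B\bigl(S(DU)-S(Dw)\bigr)\cdot De\,dy\,dt',\qquad
 Z_{\mathfrak p,\Lambda}:=\frac1\Lambda
 \Bigl(\sup_{[s,\varsigma_\Lambda]}\norm e_H^2+\cD(\varsigma_\Lambda)\Bigr).
$$
Then $\E Z_{\mathfrak p,\Lambda}^q\leq C_q$ for every $q<\infty$, uniformly in
$\mathfrak p$ and $\Lambda$.
\end{lemma}

\begin{proof}
Extend $DU$, $f$, and $n$ by zero after $\varsigma$, and consider the equation
in $V^*$
\begin{equation}\label{eq:e}
 de=r^{-2}\Bigl(-D^*\bigl[S(DU)-S(DU-De)\bigr]+f\Bigr)\,dt
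 +r^{-1}\sum_kn_k\,dW_k,\qquad e(s)=0.
\end{equation}
The operator $\mathcal A(v):=D^*[S(DU)-S(DU-Dv)]$ is hemicontinuous and
monotone. It satisfies
$$
 \langle\mathcal A(v),v\rangle\geq c\norm v_V^p-C\norm{DU}_{L^p}^p,\qquad
 \norm{\mathcal A(v)}_{V^*}\leq
 C\bigl(\norm v_V^{p-1}+\norm{DU}_{L^p}^{p-1}\bigr).
$$
Stop the data when $\Gamma+\int\norm{DU}_{L^p}^p$ reaches a given level. The
theorem of Krylov--Rozovskii \cite{KR}, \cite[Theorem~4.2.4]{LR} then gives a
unique solution of \eqref{eq:e}. By uniqueness, the solutions for different
levels are consistent, and together they define $e$.

Test \eqref{eq:frame} and \eqref{eq:e} against the same function and subtract.
The stochastic integrals and the terms containing $f$ cancel. Since
$Dw=DU-De$, we obtain \eqref{eq:w}. This holds almost surely for a countable
dense family of test functions, and hence for all of them.

It\^o's formula for the squared norm \cite[Theorem~4.2.5]{LR} gives
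$$
 \norm{e(t)}_H^2+2\cD(t)
 =r^{-2}\int_s^t\bigl(2\langle f,e\rangle+\norm n_{\ell^2(H)}^2\bigr)\,dt'+2M(t),
 \qquad
 M(t):=r^{-1}\sum_k\int_s^t(n_k,e)_H\,dW_k.
$$
If $p\geq2$, then $\cD(t)\geq cr^{-2}\int_s^t\norm e_V^p$ by \eqref{eq:mono}. If
$p<2$, then $f=0$. In either case, \eqref{eq:fn} and Young's inequality yield
$$
 \norm{e(t)}_H^2+\cD(t)\leq C\Gamma(t)+2M(t),\qquad
 \langle M\rangle_t\leq C\,\Gamma(t)\sup_{[s,t]}\norm e_H^2.
$$
Up to time $\varsigma_\Lambda$ we have $\Gamma\leq\Lambda$. The
Burkholder--Davis--Gundy inequality therefore gives
$$
 \E Z_{\mathfrak p,\Lambda}^q\leq C_q+C_q\E Z_{\mathfrak p,\Lambda}^{q/2}.
$$
The same inequality holds after stopping when $\norm e_H^2+\cD$ reaches a given
level, and then both sides are finite. Absorbing the last term and letting the
level tend to infinity proves the claim.
\end{proof}

Define
\begin{equation}\label{eq:Y}
 Y:=1+Y_0+\sup\bigl\{r^\alpha Z_{\mathfrak p,\Lambda}:\
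 \mathfrak p=(r,s,\bar x,\bar y),\ \Lambda\in2^{\mathbb Z},\
 r\leq\Lambda\leq r^{-2\ell}\bigr\}.
\end{equation}
For each $r$, there are at most $Cr^{-n_0}$ pairs $(\mathfrak p,\Lambda)$. Here
$n_0$ depends only on $d,p,\gamma$, and $C$ also depends on $T$ and $\cO$. If
$\alpha q>n_0$, Lemma~\ref{lem:comparison} bounds the $q$th moment of the
supremum by
$$
 C_q\sum_{r\text{ dyadic}}r^{\alpha q-n_0}<\infty.
$$
Thus $Y$ has moments of all orders, with bounds that do not depend on $u$.

Let $\Omega_*$ be the event on which $Y$ and $\cN$ are finite, \eqref{eq:X}
holds, and \eqref{eq:w} holds for every grid datum. It has probability one.
\emph{We fix $\omega\in\Omega_*$ until the end of the proof of
\eqref{eq:main}.} All later choices may depend on this realization.

\subsection{Intrinsic cylinders and the vanishing of the rescaled noise}

Consider a point $z=(t_0,x_0)$ and a triple $(r,A,\mu)$. Here $r\leq\frac12$ is
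dyadic, $A$ is a constant of the same type as $Du$, and $\mu>0$. Put
$$
 \lambda:=\abs A+\mu,\qquad \tau:=r^2\lambda^{2-p},\qquad
 I:=(t_0-\tau,t_0+\tau),\qquad \mathbb B_t:=\xi_z(t)+B_r.
$$

\begin{definition}[Admissible triple]\label{def:adm}
The triple $(r,A,\mu)$ is admissible at $z$ if $I\subset(0,T)$,
$\mathbb B_t\subset\cO$ for all $t\in I$, and the following conditions hold.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} $r^\alpha(1+\lambda)\leq\mu$ and $\lambda\leq r^{-\ell}$.
\item\label{A2}
$\displaystyle\fint_I\fint_{\mathbb B_t}\abs{Du-A}^p\,dx\,dt\leq\mu^p$.
\item\label{A3} For \eqref{eq:P} only: the mean $\bar u(t)$ of $u(t)$ over
$\mathbb B_t$ satisfies, for every $t\in I$,
$$
 \fint_{\mathbb B_t}\abs{u(t)-\bar u(t)}^2\,dx\leq r^2\lambda^2,\qquad
 1+\abs{\bar u(t)}\leq r^{-\gamma/2}\lambda^{p/2}.
$$
\end{enumerate}
\end{definition}

Condition \ref{A1} implies \eqref{eq:tau}. It also gives
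\begin{equation}\label{eq:lambda}
 1+\lambda\leq r^{-\alpha}\lambda,\qquad
 \lambda\leq r^{-\alpha}\mu,\qquad
 r\lambda=\tau^{1/2}\lambda^{p/2}\leq r^{\gamma/2}\lambda^{p/2}.
\end{equation}
In the next statement, norms over $Q_\rho$ refer to the variables $(\hat t,y)$,
where $\hat t:=(t-t_0)/\tau$.

\begin{proposition}[Pathwise blow-up]\label{prop:blowup}
There are $c>0$ and $C_1=C_1(d,N,p)\geq1$ with the following property. Let
$(r,A,\mu)$ be admissible at $z$, with $r\leq\min\{c,Y^{-1/\alpha}\}$. Then there
is a grid datum of radius $r$ such that $[s,\varsigma]$ contains all times with
$\abs{\hat t}\leq\frac12$, and
\begin{gather}
 \sup_{\abs{\hat t}\leq1/2}\abs{\xi(t)-\xi_z(t)}\leq r^{3/2},\label{eq:close}\\
 \sup_{\abs{\hat t}\leq1/2}\norm{e(t)}_H+\norm{De}_{L^p(Q_{1/2})}
 \leq r^\alpha\mu,\label{eq:small}\\
 \norm{Dw-A}_{C^{\beta_0}(Q_{1/8})}\leq C_1\mu.\label{eq:smooth}
\end{gather}
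\end{proposition}

\begin{proof}
We decrease $c$ several times to absorb constants into powers of $r$.

\emph{Choice of the datum.} By \eqref{eq:tau}, the mesh satisfies
$\varepsilon\leq\tau/4$. Choose a grid time $s\in(t_0-\tau,t_0-\tau/2]$. Choose
grid points $\bar x$ and $\bar y$ within distance $\sqrt d\,\varepsilon$ of $x_0$
and $\xi_z(s)$, respectively. Let $I_*:=[s,t_0+\tau/2]\subset I$. Since
$\varepsilon^{\gamma/2}\leq r^2$ and $Y\leq r^{-\alpha}$, \eqref{eq:X} gives
$$
 \abs{\xi(t)-\xi_z(t)}\leq CYr^2\leq r^{3/2}\qquad\text{for }t\in I_*.
$$
This proves \eqref{eq:close}. It also shows that the closure of
$\xi(t)+B_{r/2}$ lies in $\mathbb B_t$ for $t\in I_*$. Hence
$I_*\subset[s,\varsigma]$, and \ref{A2} gives
\begin{equation}\label{eq:DU}
 \fint_{I_*}\norm{DU}_{L^p(B)}^p\,dt\leq C\lambda^p,\qquad
 \norm{DU-A}_{L^p(Q_{1/2})}\leq(2\abs{B_1})^{1/p}\mu.
\end{equation}

\emph{Size of the noise.} We claim that
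\begin{equation}\label{eq:hsmall}
 \Bigl(\fint_{I_*}h^2\,dt\Bigr)^{1/2}\leq Cr^{\gamma/3}\lambda^{p/2}.
\end{equation}
The first term in \eqref{eq:h} occurs only if $p\geq2$. In that case,
\eqref{eq:X} and \eqref{eq:tau} give
$$
 \abs{\xi(t)+ry-\bar x}\leq C(r+Y\tau^{1/3})\leq Cr^{1/2-\alpha},
 \qquad\text{so}\qquad\abs\delta\leq Cr^{\gamma/2-\alpha}.
$$
By \eqref{eq:DU} and \eqref{eq:lambda}, the mean-square norm of $DU$ is at most
$C\lambda\leq C(1+\lambda)^{p/2}\leq Cr^{-\alpha p}\lambda^{p/2}$. Since
$\gamma/2-\alpha-\alpha p\geq\gamma/3$, this term obeys \eqref{eq:hsmall}.

For \eqref{eq:M}, we have $\abs g^2\leq K^2(1+\abs U)^p$. Therefore
$$
 \Bigl(\fint_{I_*}\norm G_{L^2(B)}^2\,dt\Bigr)^{1/2}
 \leq Cr(1+\lambda)^{p/2}\leq Cr^{1-\alpha p}\lambda^{p/2}.
$$
For \eqref{eq:P}, compare $g$ with the value $g(t,\xi_z(t),\bar u(t))$, which
does not depend on $y$. Assumption~\ref{ass} and \ref{A3} give, for $t\in I_*$,
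$$
 \norm{G(t)}_{L^2(B)}
 \leq C\bigl(r^\gamma(1+\abs{\bar u(t)})+(r\lambda)^\gamma+r\lambda\bigr)
 \leq C\bigl(r^{\gamma/2}+r^{\gamma-\alpha p}\bigr)\lambda^{p/2}.
$$
Here we used \eqref{eq:lambda} and $\lambda^\gamma\leq(1+\lambda)^{p/2}$. This
proves \eqref{eq:hsmall}.

\emph{Size of the error.} Since $r^{-2}\tau=\lambda^{2-p}$, \eqref{eq:hsmall}
implies
$$
 r^{-2}\int_{I_*}h^2\,dt\leq Cr^{2\gamma/3}\lambda^2.
$$
If $p\geq2$, then $1<p'\leq2$. Jensen's inequality and $\lambda\geq r^\alpha$
give
$$
 r^{-2}\int_{I_*}h^{p'}\,dt
 \leq Cr^{\gamma/3}\lambda^{2}\lambda^{-p(1-p'/2)}
 \leq Cr^{\gamma/3-\alpha p}\lambda^2.
$$
Thus $\Gamma(t_0+\tau/2)\leq r^{\gamma/4}\lambda^2$. Choose a dyadic $\Lambda$
between $r^{\gamma/4}\lambda^2$ and $2r^{\gamma/4}\lambda^2$. By \ref{A1}, we
have $r\leq\Lambda\leq r^{-2\ell}$, so $\Lambda$ is one of the levels in
\eqref{eq:Y}. Moreover, $\varsigma_\Lambda\geq t_0+\tau/2$. Hence
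\begin{equation}\label{eq:energy-small}
 \sup_{I_*}\norm e_H^2+\cD(t_0+\tau/2)
 \leq Yr^{-\alpha}\Lambda\leq2r^{\gamma/4-2\alpha}\lambda^2
 \leq r^{\gamma/5}\lambda^2.
\end{equation}
Apply \eqref{eq:mono-int} on $Q_{1/2}$ with $F=DU/\lambda$ and $F'=Dw/\lambda$.
In the variables $(\hat t,y)$,
$$
 \Theta\leq\lambda^{-p}\tau^{-1}r^2\,\cD(t_0+\tau/2)
 =\lambda^{-2}\cD(t_0+\tau/2)\leq r^{\gamma/5}.
$$
Together with \eqref{eq:energy-small}, this bounds the left side of
\eqref{eq:small} by
$$
 Cr^{\gamma/(10p)}\lambda=Cr^{10\alpha}\lambda\leq Cr^{9\alpha}\mu.
$$
This proves \eqref{eq:small}.

\emph{Regularity of the comparison map.} By \eqref{eq:w} and the definition of
$\tau$, the function $w/\lambda$ solves \eqref{eq:det} in the variables
$(\hat t,y)\in Q_{1/2}$. It belongs to the class required in
Proposition~\ref{prop:linear}. By \eqref{eq:DU} and \eqref{eq:small},
$$
 \norm{Dw-A}_{L^p(Q_{1/2})}\leq C_0\mu,\qquad C_0:=(2\abs{B_1})^{1/p}+1.
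$$
Proposition~\ref{prop:linear}, applied to $w/\lambda$, $A/\lambda$, and
$\mu/\lambda$, gives \eqref{eq:smooth}.
\end{proof}

\section{The pathwise iteration}\label{sec:iteration}

Let $\eta_\rho$ be a standard mollifier on $\R^d$ supported in $B_\rho$. The
next proposition passes from one admissible triple to the next. It also controls
a spatial average of $Du$ at each individual time.

\begin{proposition}[Improvement at the next scale]\label{prop:step}
There are a dyadic number $\theta=\theta(d,N,p,\gamma)\leq1/32$ and a constant
$c>0$ with the following property. Let $(r,A,\mu)$ be admissible at $z$, with
$r\leq\min\{c,Y^{-1/\alpha}\}$. Then there is $A'$ with
$\abs{A'-A}\leq C_1\mu$ such that $(\theta r,A',\mu/2)$ is admissible at $z$.
Moreover,
\begin{equation}\label{eq:moll}
 \bigl|(Du(t)*\eta_{r/32})(x)-A\bigr|\leq C\mu
 \qquad\text{if }\abs{t-t_0}<\frac\tau8\text{ and }
 \abs{x-\xi_z(t)}\leq\frac r{32}.
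\end{equation}
\end{proposition}

\begin{proof}
Take the grid datum from Proposition~\ref{prop:blowup}, and let $A'$ be the value
of $Dw$ at $(\hat t,y)=(0,0)$. Then $\abs{A'-A}\leq C_1\mu$ by
\eqref{eq:smooth}. Primes denote the quantities attached to
$(\theta r,A',\mu/2)$. Since $\lambda'=\abs{A'}+\mu/2$,
\begin{equation}\label{eq:comparable}
 \frac{\lambda}{2(C_1+1)}\leq\lambda'\leq(C_1+1)\lambda.
\end{equation}
Choose $\theta$ so small that, for every ratio $\lambda'/\lambda$ permitted by
\eqref{eq:comparable},
\begin{equation}\label{eq:theta}
\begin{gathered}
 \theta^3\leq\theta^2(\lambda'/\lambda)^{2-p}\leq\theta,\qquad
 C_1(3\theta)^{\beta_0}\leq\tfrac14,\\
 (C_1+1)\theta^\alpha\leq\tfrac12,\qquad
 2\theta^{\gamma/2}\leq(\lambda'/\lambda)^{p/2}.
\end{gathered}
\end{equation}
The constant $c$ is chosen after $\theta$.

The first condition in \eqref{eq:theta} says that
$\theta^3\tau\leq\tau'\leq\theta\tau$. Thus $I'\subset I$, and clearly
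$\mathbb B'_t\subset\mathbb B_t$. The third condition gives \ref{A1} for the new
triple, because
$$
 (\theta r)^\alpha(1+\lambda')\leq(C_1+1)\theta^\alpha\mu\leq\mu/2,\qquad
 \lambda'\leq(C_1+1)r^{-\ell}\leq(\theta r)^{-\ell}.
$$

In the variable $y$, the ball $\mathbb B'_t$ becomes $y(t)+B_\theta$, where
$y(t):=(\xi_z(t)-\xi(t))/r$. By \eqref{eq:close},
$\abs{y(t)}\leq r^{1/2}\leq\theta$. The new cylinder therefore lies within
distance $3\theta$ of the origin in the variables $(\hat t,y)$. On this cylinder,
\eqref{eq:smooth} and \eqref{eq:theta} give
\begin{equation}\label{eq:flat}
 \abs{Dw-A'}\leq\mu/4.
\end{equation}
Its volume in these variables is at least $\abs{B_1}\theta^{d+3}$. Since
$DU=Dw+De$, \eqref{eq:small} yields
$$
 \Bigl(\fint_{I'}\fint_{\mathbb B'_t}\abs{Du-A'}^p\,dx\,dt\Bigr)^{1/p}
 \leq\frac\mu4+C\theta^{-(d+3)/p}r^\alpha\mu\leq\frac\mu2.
$$
This is \ref{A2}.

For \eqref{eq:P}, we must also check \ref{A3}. Fix $t\in I'$, and use
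$u=r(w+e+\pi)$. Comparing $u$ with the constant $r(w(t,y(t))+\pi(t))$ and using
\eqref{eq:flat} and \eqref{eq:small}, we find
$$
 \Bigl(\fint_{\mathbb B'_t}\abs{u-\bar u'(t)}^2\,dx\Bigr)^{1/2}
 \leq r\Bigl(\theta\bigl(\abs{A'}+\tfrac\mu4\bigr)
 +C\theta^{-d/2}r^\alpha\mu\Bigr)\leq\theta r\lambda'.
$$
Next, \ref{A3} for the old triple and \eqref{eq:lambda} give
$$
 \abs{\bar u'(t)-\bar u(t)}\leq\theta^{-d/2}r\lambda
 \leq\theta^{-d/2}r^{\gamma/2}\lambda^{p/2}\leq r^{-\gamma/2}\lambda^{p/2}.
$$
By the last condition in \eqref{eq:theta},
$$
 1+\abs{\bar u'(t)}\leq2r^{-\gamma/2}\lambda^{p/2}
 \leq(\theta r)^{-\gamma/2}(\lambda')^{p/2}.
$$
Hence the new triple is admissible.

Finally, let $(t,x)$ be as in \eqref{eq:moll}. In the variable $y$, the mollifier
becomes a translate $\tilde\eta$ of $\eta_{1/32}$, supported in $B_{1/8}$. Thus
$$
 (Du(t)*\eta_{r/32})(x)-A
 =\int_B(Dw(t)-A)\,\tilde\eta\,dy+\langle De(t),\tilde\eta\rangle.
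$$
This holds at every such time, because $U$, $e$, and $w$ are continuous in time
as distributions. The first term is at most $C_1\mu$ by \eqref{eq:smooth}. The
second is at most $C\norm{e(t)}_H\leq C\mu$. For \eqref{eq:P}, this follows by
integration by parts, and for \eqref{eq:M} it follows from
$\tilde\eta\in H_0^1(B)$.
\end{proof}

The iteration can be started at every point, because the amplitude may be taken
as large as $r^{-\ell}$.

\begin{lemma}[The first admissible triple]\label{lem:start}
Let $\cK\subset(0,T)\times\cO$ be compact, and put
$$
 \kappa_0:=\max\Bigl\{\frac1\alpha,\ \frac{\max\{p,2\}}{2\ell-d-2}\Bigr\}.
$$
There is a deterministic $c_\cK\in(0,\frac12]$ such that $(r,0,r^{-\ell})$ is
admissible at every $z\in\cK$ whenever $r$ is dyadic and
$r\leq c_\cK(Y+\cN)^{-\kappa_0}$.
\end{lemma}

\begin{proof}
Here $\lambda=\mu=r^{-\ell}$, so \ref{A1} holds as soon as
$r^\alpha\leq\frac12$. Since $Y\leq r^{-\alpha}$, \eqref{eq:tau} and \eqref{eq:X}
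give $\tau\leq r^\gamma$ and $\abs{\xi_z(t)-x_0}\leq r^{\gamma/3-\alpha}$ for
$t\in I$. The cylinder is therefore contained in $(0,T)\times\cO$ if $c_\cK$ is
small.

By \eqref{eq:ell}, the exponent $2\ell-d-2$ is positive. For small $c_\cK$, the
choice of $\kappa_0$ ensures that
$$
 \abs{B_1}^{-1}\bigl(\cN^p+\cN^2\bigr)\leq r^{d+2-2\ell}=r^{d+2}\lambda^2.
$$
Since $\tau r^d\lambda^p=r^{d+2}\lambda^2$, this gives \ref{A2}. For
\eqref{eq:P}, it also gives $\fint_{\mathbb B_t}\abs u^2\leq r^2\lambda^2$, which
implies the first inequality in \ref{A3}. By \eqref{eq:lambda} and
$\lambda\geq1$,
$$
 1+\abs{\bar u(t)}\leq1+r\lambda\leq2\lambda^{p/2}
 \leq r^{-\gamma/2}\lambda^{p/2},
$$
which is the second.
\end{proof}

\section{H\"older continuity and the estimate in expectation}\label{sec:final}

The durations of the intrinsic cylinders vary from point to point, but their
radii do not. We can therefore compare different points through one sequence of
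spatial mollifications.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cK\subset(0,T)\times\cO$ be compact. After enlarging $\cK$, we may assume
that it is the closure of its interior. Decrease $c_\cK$ so that it does not
exceed the constant $c$ in Proposition~\ref{prop:step}. Let $r_0$ be the largest
dyadic number not exceeding $c_\cK(Y+\cN)^{-\kappa_0}$, and set
$$
 r_i:=\theta^ir_0,\qquad \mu_i:=2^{-i}r_0^{-\ell},\qquad
 F_i(t,x):=(Du(t)*\eta_{r_i/32})(x).
$$
Then $Y\leq r_i^{-\alpha}$ for all $i\geq0$.

Fix $z\in\cK$. Lemma~\ref{lem:start} and Proposition~\ref{prop:step} produce
admissible triples $(r_i,A_i(z),\mu_i)$ with $A_0(z)=0$ and
$\abs{A_{i+1}(z)-A_i(z)}\leq C_1\mu_i$. Hence $A_i(z)$ converges to a limit
$A(z)$, and
\begin{equation}\label{eq:limit}
 \abs{A(z)-A_i(z)}\leq2C_1\mu_i,\qquad \abs{A(z)}\leq2C_1\mu_0.
\end{equation}

Let $z'=(t',x')$ satisfy $\abs{z'-z}\leq r_i^{b+1}$, and let $\tau_i$ be the
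intrinsic time of the $i$th triple. By \eqref{eq:tau}, \eqref{eq:X}, and $b>4$,
$$
 \abs{t'-t_0}<\frac{\tau_i}8,\qquad
 \abs{x'-\xi_z(t')}\leq r_i^{b+1}+r_i^{(b+1)/3-\alpha}\leq\frac{r_i}{32},
$$
provided that $c_\cK$ is small. Thus \eqref{eq:moll} and \eqref{eq:limit} give
\begin{equation}\label{eq:Fi}
 \abs{F_i(z')-A(z)}\leq C\mu_i
 \qquad\text{whenever }z\in\cK\text{ and }\abs{z'-z}\leq r_i^{b+1}.
\end{equation}
Taking $z'=z$ shows that $F_i\to A$ uniformly on $\cK$. The same mollifications
converge to $Du$ in $L^p_{\mathrm{loc}}$. Hence $A$ represents $Du$ in the
interior of $\cK$.

Now let $z,z'\in\cK$ with $\abs{z-z'}\leq r_i^{b+1}$. Applying \eqref{eq:Fi} to
the pairs $(z,z')$ and $(z',z')$ gives $\abs{A(z)-A(z')}\leq C\mu_i$. Define
$\beta$ by
$$
 \theta^{\beta(b+1)}=\tfrac12,
$$
so that $0<\beta(b+1)<1$. If $0<\abs{z-z'}\leq r_0^{b+1}$, choose $i$ with
$r_{i+1}^{b+1}<\abs{z-z'}\leq r_i^{b+1}$. If $\abs{z-z'}>r_0^{b+1}$, use the
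second bound in \eqref{eq:limit}. In both cases,
$$
 \abs{A(z)-A(z')}\leq C\mu_0\,r_0^{-\beta(b+1)}\abs{z-z'}^\beta
 \leq Cr_0^{-\ell-1}\abs{z-z'}^\beta.
$$
This proves \eqref{eq:main} with $\kappa:=(\ell+1)\kappa_0$. The event $\Omega_*$
does not depend on $\cK$. An exhaustion by compact sets therefore gives a
continuous representative on all of $(0,T)\times\cO$.

It remains to let $\omega$ vary. The radius $r_0$ and the triples depend on the
realization, but the continuous representative does not depend on these choices.
On $\Omega_*$, it is the pointwise limit of $Du*\eta_{1/n}$, which is jointly
measurable in $(\omega,t,x)$. Its H\"older norm is a supremum over a countable
dense set of points and pairs, and is therefore a random variable. Taking moments
in \eqref{eq:main} and using the bounds for $Y$ proves \eqref{eq:main-mean}.
\end{proof}

We close with a comment on the scope of the theorem.

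\begin{remark}
The threshold $2d/(d+2)$ cannot be lowered in the class of
Definition~\ref{def:sol}, even without noise. If $1<p<2d/(d+2)$ and $0\in\cO$,
then for suitable constants $c>0$ the classical separable functions
$$
 c\,(T-t)^{1/(2-p)}\abs x^{-p/(2-p)}\qquad\text{and}\qquad
 c\,(T-t)^{1/(2-p)}\abs x^{-2/(2-p)}
$$
are unbounded solutions of \eqref{eq:P}, with $N=1$, and of \eqref{eq:M},
respectively. The theorem does not address boundary regularity or the optimal
value of $\beta$. For $p<2$, it does not cover transport noise or, in
\eqref{eq:M}, coefficients $g$ that grow faster than $\abs u^{p/2}$.
\end{remark}

\end{document}
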